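\documentclass{amsart}

\usepackage{amssymb, amsthm}

\newtheorem{MainThm}{Theorem}
\newtheorem{Prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\theoremstyle{remark}
\newtheorem{Sit}[Prop]{Situation}
\newtheorem*{Notation}{Notation}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}
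\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}

\title[Tamagawa numbers of motives over function fields]
{Tamagawa numbers of motives over function fields and duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of the Bloch--Kato Tamagawa number formula, including its $p$-part, for motives of smooth projective varieties over a global function field of characteristic $p$. There is no condition on the reduction, on the Hodge numbers or on $p$. The formula holds unconditionally in weights $\le -3$, and in weight $-1$ when the $L$-value is non-zero. When this value is zero, we obtain the $p$-part of the leading coefficient if a $p$-adic height pairing is non-degenerate. The local terms are locally compact groups with a duality and a canonical measure. They play the role that N\'eron models play for abelian varieties. Their construction rests on the local compactness of the integral de Rham cohomology of overconvergent $F$-crystals.
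\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Aim of the paper}

Let $K$ be a global function field of characteristic $p$. Let $M = h^{i}(X)(n)$ be the motive of weight $w = i - 2n$ attached to a smooth projective variety $X$ over $K$. The Tamagawa number conjecture of Bloch and Kato \cite[Conj.\ 5.15]{BK90}, originally stated over $\Q$, expresses $L(M, 0)$ through the order of a Tate--Shafarevich group and the volumes of groups $A(K_{v})$ of ``local points'' of $M$. Over $K$, the prime-to-$p$ part of the analogous formula is a standard consequence of the trace formula. The problem is the $p$-part. It is not governed by a Galois representation, and at a place of bad reduction one first has to find the group $A(K_{v})$ and its measure.

In this paper we construct these groups and measures for arbitrary reduction, prove local and global duality for them, and deduce the Tamagawa number formula.

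For an abelian variety, the local terms are supplied by the N\'eron model. The formula is then that of Birch and Swinnerton-Dyer, proved by Kato and Trihan \cite{KT03} when the Tate--Shafarevich group is finite. Grothendieck \cite[Exp.\ IX, \S 0.1]{Gro72} suggested that N\'eron models should have a counterpart for motives of all weights. Suzuki \cite{Suz19} constructed N\'eron models of $1$-motives, proved a local duality for them, and raised the questions of more general motives and of global duality. The special value formula for $1$-motives over $K$ is due to Geisser and Suzuki \cite{GS22}.

In higher weights, Milne \cite{Mil86} treated zeta functions of smooth projective varieties over finite fields. Kato \cite{Kat19} defined syntomic complexes for uniform $F$-crystals on log smooth schemes and used them to study the conjecture. Coefficients that extend in this way to the compactification of a curve have no wild ramification. Brinon and Trihan \cite{BT19} give a formula of Milne's type for overconvergent $F$-isocrystals. It assumes that integral log crystals are given on a hypercovering, and its terms are defined from these auxiliary global data. Lazda \cite{Laz26} recently proved local Tate duality for $p$-complete syntomic cohomology with coefficients, in the condensed derived category, and announced a global duality. We use an overconvergent version of syntomic cohomology. For an abelian variety, overconvergence is what singles out the local points among all cohomology classes. In general, it is what produces the measure.

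\subsection{Main results}

An \emph{overconvergent $F$-crystal} $T$ is a lattice $D$, stable under the connection, in an overconvergent $F$-isocrystal $V$. The Frobenius $\varphi$ need not preserve $D$. We write $T^{\vee}$ for the dual of $T$ twisted by $\Z_{p}(1)$, and $V^{\vee}$ for its isocrystal.

Let $v$ be a place of $K$. We will define a syntomic complex $\RG(K_{v}, T)$ over the integral Robba ring and a complex $\RG(K_{v}, V)$ over the full Robba ring. Put
\begin{gather*}
J_{v}(T) = \Cone\bigl(\RG(K_{v}, T) \to \RG(K_{v}, V)\bigr), \\
A_{v}(T) = H^{0} J_{v}(T), \qquad B_{v}(T) = H^{1} J_{v}(T).
\end{gather*}
If $T$ is pure of negative weight, then $H^{0}(K_{v}, V) = 0$ and $A_{v}(T)$ is the kernel of $H^{1}(K_{v}, T) \to H^{1}(K_{v}, V)$. This is the form that the group $H^{1}_{f}$ of Bloch and Kato takes for $l \ne p$. The group $B_{v}(T)$ is the analogue of the Weil--Ch\^atelet group. The tangent space is replaced by a two-term complex $\ft_{v}$. Its term $\ft_{v}^{0}$ is an extension of the $K_{v}$-vector spaces $(D/p)/\Fil^{-m}$ for $m \ge 0$, where $\Fil$ is the Hodge filtration. Its term $\ft_{v}^{1}$ is an extension of the same spaces for $m \ge 1$, tensored with $\Omega^{1}_{K_{v}}$.

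\begin{MainThm} \label{main: local} \leavevmode
\begin{enumerate}
\item \label{item: local duality}
The groups $H^{i} J_{v}(T)$ and $H^{2 - i}(K_{v}, T^{\vee})$ are locally compact and Pontryagin dual to each other.
\item \label{item: measure}
Haar measures on $\ft_{v}^{0}$ and $\ft_{v}^{1}$ determine a pair of Haar measures on $A_{v}(T)$ and $B_{v}(T)$, up to a common positive factor.
\item \label{item: compact}
If $H^{0}(K_{v}, V) = 0$ and the groups $A_{v}(T)[p]$ and $A_{v}(T^{\vee})[p]$ are finite, then $A_{v}(T)$ is compact and $B_{v}(T)$ is discrete. These two groups are finite if $T$ is ordinary over $\overline{K}_{v}$ or comes from a $p$-divisible group.
\item \label{item: abelian}
If $T$ comes from an abelian variety $G$ over $K$, with any reduction at $v$, then $A_{v}(T)$ is the $p$-adic completion of $G(K_{v})$ and $\ft_{v} = \Lie G_{K_{v}}$. With the counting measure on $B_{v}(T)$, the measure on $A_{v}(T)$ is the classical one.
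\end{enumerate}
\end{MainThm}

At a place of good reduction, the volume of the integral points is given by the Euler factor (Prop.\ \ref{prop: good reduction}), as it is in \cite[Thm.\ 4.1]{BK90}.

Now let $U$ be the complement of a finite set $S$ of places, and let $T$ be defined over $U$. We take $S$ large enough for Situation \ref{sit: global} to hold. Write $H^{i}(U, T)$ and $H^{i}(U, V/T)$ for overconvergent syntomic cohomology, and $L_{S}(T, s)$ for the Euler product over $U$. Put
\[
A = \bigoplus_{v \in S} A_{v}(T), \qquad
B = \bigoplus_{v \in S} B_{v}(T), \qquad
\Sel(T) = \Ker\bigl(H^{1}(U, V/T) \to B\bigr).
\]
Let $\Sha(T)$ be the quotient of $\Sel(T)$ by its maximal divisible subgroup. The global tangent complex $\ft_{U}$ is discrete and cocompact in $\bigoplus_{v \in S} \ft_{v}$. We normalize the Haar measures so that both of its terms have covolume $1$. This fixes the measures on $A$ and $B$ up to a common factor. The Pontryagin dual is denoted by $\PD$.

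\begin{MainThm} \label{main: global} \leavevmode
\begin{enumerate}
\item \label{item: PT}
There is an exact sequence
\begin{multline*}
0 \to H^{0}(U, V/T) \to A \to H^{2}(U, T^{\vee})^{\PD} \\
\to H^{1}(U, V/T) \to B \to H^{1}(U, T^{\vee})^{\PD} \to H^{2}(U, V/T).
\end{multline*}
The group $\Sel(T)$ is cofinitely generated, of some corank $r$, and $\Sha(T)$ is finite.
\item \label{item: height}
Let $T$ be pure of weight $-1$. Then $\Sha(T)$ and $\Sha(T^{\vee})$ are dual to each other. The modules $H^{1}(U, T)/\tor$ and $H^{1}(U, T^{\vee})/\tor$ are free of rank $r$ over $\Z_{p}$, and there is a canonical $\Q_{p}$-valued pairing $h$ between them. The order of $L_{S}(T, s)$ at $s = 0$ is at least $r$, with equality if and only if $h$ is non-degenerate.
\item \label{item: formula}
Let $T$ be pure of weight $w \le -1$. If $w = -2$, assume that $L_{S}(T, s)$ has no pole at $s = 0$. If $w = -1$, assume that $h$ is non-degenerate. Then $H^{0}(U, V/T)$ is discrete and cocompact in $A$, and $B \to H^{0}(U, V^{\vee}/T^{\vee})^{\PD}$ is a local isomorphism. For the induced measures,
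\[
\Bigl| \lim_{s \to 0} \frac{L_{S}(T, s)}{(1 - p^{-s})^{r}} \Bigr|_{p}^{-1}
=
\frac{\# \Sha(T)}{|\disc h|_{p}} \cdot
\frac{\vol\bigl(A / H^{0}(U, V/T)\bigr)}{\vol\bigl(H^{0}(U, V^{\vee}/T^{\vee})^{\PD}\bigr)}.
\]
For $w \le -2$ we have $r = 0$, and we put $\disc h = 1$.
\end{enumerate}
\end{MainThm}

If $B$ is discrete and is given the counting measure, then the last denominator is simply $\# H^{0}(U, V^{\vee}/T^{\vee})$.

We return to $M = h^{i}(X)(n)$. Enlarge $S$ so that $X$ has good reduction over $U$. The crystalline realization $V_{p}$ of $M$ is overconvergent (see \cite{Laz16}). Choose an overconvergent $F$-crystal $T_{p}$ in it, enlarging $S$ again if necessary. For $l \ne p$, choose any lisse lattice $T_{l}$ in the $l$-adic realization $V_{l}$, and let $\Sha(T_{l})$ be the kernel of $H^{1}(U, V_{l}/T_{l}) \to \bigoplus_{v \in S} H^{1}(K_{v}, V_{l}/T_{l})$. Put
\begin{gather*}
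A(K_{v}) = A_{v}(T_{p}) \oplus \bigoplus_{l \ne p} H^{0}(K_{v}, V_{l}/T_{l}), \\
H^{0}(M \otimes \Q/\Z) = \bigoplus_{l} H^{0}(U, V_{l}/T_{l}), \qquad
\Sha(M) = \bigoplus_{l} \Sha(T_{l}),
\end{gather*}
where the last two sums include $l = p$. Let $M^{\vee}$ be the dual of $M$ twisted by $1$.

\begin{MainThm} \label{main: motives}
Assume that $w \le -3$, or that $w = -1$ and $L_{S}(M, 0) \ne 0$. Then $\Sha(M)$ is finite, and so are the prime-to-$p$ parts of all the groups below. With the counting measures on these parts, we have an equality of positive real numbers
\[
|L_{S}(M, 0)|
=
\# \Sha(M) \cdot
\frac{\vol\bigl(\prod_{v \in S} A(K_{v}) \big/ H^{0}(M \otimes \Q/\Z)\bigr)}
{\vol\bigl(H^{0}(M^{\vee} \otimes \Q/\Z)^{\PD}\bigr)}.
\]
\end{MainThm}

This is the function field form of the Bloch--Kato formula.

\subsection{Remarks and organization}

The idea of the construction is as follows. A syntomic complex is the fiber of a map $1 - \varphi \colon N \to E$ between two integral de Rham complexes, and the tangent complex is the cone of the inclusion $N \to E$. On a proper base, $N$ and $E$ have finitely generated cohomology, and the two maps can be compared by determinants. This is the mechanism behind \cite{Mil86} and \cite{KT03}. On an open curve, finite generation fails even modulo torsion \cite{ES18}. We show that the cohomology is still locally compact. The two maps can therefore be compared by Haar measures. No model over the valuation ring is needed, and this is why wild ramification causes no difficulty.

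We do not construct group schemes over the valuation ring. We also do not compare $H^{1}(U, T)$ with groups of algebraic cycles, which is a form of the Tate conjecture, and we do not prove that $h$ is non-degenerate. Poles in weight $-2$ are not treated. The Selmer group is defined relative to $U$: the condition at a point of $U$ is that a class extends over that point. We allow $A_{v}$ to be non-compact and $B_{v}$ to be non-discrete because unipotent groups occur in syntomic cohomology, as they do for supersingular K3 surfaces.

In \S \ref{sec: measures} we set up Haar measures on complexes. In \S \ref{sec: de Rham} we prove the local compactness of integral de Rham cohomology. In \S \ref{sec: local} we prove the first three parts of Thm.\ \ref{main: local}. In \S \ref{sec: global} we prove Thm.\ \ref{main: global} and Thm.\ \ref{main: motives}. In \S \ref{sec: comparison} we compute the measure for good reduction and for abelian varieties. The earlier sections do not depend on that computation.

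\begin{Notation}
All complexes are bounded, and $\Fib(f) = \Cone(f)[-1]$. For a complex with finite cohomology, $\chi$ is the product of the numbers $(\# H^{i})^{(-1)^{i}}$. We normalize $|p|_{p} = p^{-1}$. Weights are integers and refer to a fixed embedding $\overline{\Q}_{p} \to \mathbb{C}$. Witt vectors are denoted by $W$, and their Frobenius by $\Fr$.
\end{Notation}

\section{Haar measures on complexes}
\label{sec: measures}

In this section, a module is a Hausdorff topological $\Z_{p}$-module. A morphism is a homomorphism that is continuous on every compact submodule. We often use Baire's theorem in the following form: if a compact group is a countable union of cosets of closed subgroups, then one of these subgroups is open. In particular, a countable compact group is finite. Also, a continuous homomorphism of $\sigma$-compact locally compact groups with countable kernel and cokernel is a local isomorphism. For a related formalism for complexes of locally compact groups, see the appendices of \cite{Oes84}.

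\begin{Def}
A \emph{model} of a complex $X$ is a subcomplex $L$ with compact terms such that $X/L$ has countable cohomology. We call $X$ a \emph{Tate complex} if every subcomplex with compact terms is contained in a model. It is \emph{strict} if, moreover, the coboundaries meet every compact submodule in a closed subset.
\end{Def}

The models of a Tate complex form a directed set. If $L \subset L'$ are models, then $L'/L$ has compact and countable, hence finite, cohomology. The kernel of $H^{i} L \to H^{i} X$ is countable. So $X$ is strict if and only if these kernels are finite for one model, or equivalently for all models. In this case $H^{i} X$ has a unique locally compact group topology for which the maps $H^{i} L \to H^{i} X$ are local isomorphisms. It is $\sigma$-compact. Morphisms induce continuous maps on cohomology. A quasi-isomorphism of Tate complexes preserves strictness and these topologies.

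\begin{Def}
A \emph{measure} on a Tate complex is a positive real function $\mu$ on its models such that $\mu(L') = \chi(L'/L) \mu(L)$ whenever $L \subset L'$.
\end{Def}

A measure exists and is unique up to a scalar. We give $X[\pm 1]$ the measure $\mu^{-1}$. If $X$ has countable cohomology, then $0$ is a model, and the \emph{counting measure} is defined by $\mu(0) = 1$. If each term of $X$ has a compact open submodule of countable index, then $X$ is a Tate complex, and Haar measures on its terms define a measure by alternating product.

If $X$ is strict, then Haar measures $\mu_{i}$ on the groups $H^{i} X$ define a measure by
\[
\mu(L) = \prod_{i} \mu_{i}(H^{i} L)^{(-1)^{i}},
\]
where $\mu_{i}$ is pulled back along the local isomorphism $H^{i} L \to H^{i} X$. Conversely, $\mu$ determines the $\mu_{i}$ up to scalars with alternating product $1$. If all the $H^{i} X$ are compact, we put $\vol(X) = \prod_{i} \mu_{i}(H^{i} X)^{(-1)^{i}}$.

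Haar measures on the terms of a finite exact sequence are called \emph{compatible} if the images of the maps can be given Haar measures such that Fubini's formula holds in each resulting short exact sequence. The zero groups at the two ends have mass $1$.

\begin{Prop} \label{prop: cones}
Let $f \colon X \to Y$ be a morphism of Tate complexes with measures $\mu_{X}$ and $\mu_{Y}$.
\begin{enumerate}
\item \label{item: cone measure}
$\Cone(f)$ is a Tate complex with a natural measure $\mu_{Y}/\mu_{X}$. The two measures obtained in this way on the total complex of a commutative square agree. Homotopic morphisms have cones that are isomorphic together with their measures.
\item \label{item: cone strict}
If $X$ and $Y$ are strict and the maps $H^{i} f$ have closed images, then $\Cone(f)$ is strict.
\item \label{item: cone sequence}
If $X$, $Y$ and $\Cone(f)$ are strict, then the Haar measures on the long exact sequence are compatible.
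\end{enumerate}
\end{Prop}

\begin{proof}
\eqref{item: cone measure}
Take models with $f(L_{X}) \subset L_{Y}$. The complexes $L = \Cone(L_{X} \to L_{Y})$ are models of $\Cone(f)$, and every compact subcomplex lies in one of them. Assign to $L$ the value $\mu_{Y}(L_{Y})/\mu_{X}(L_{X})$. This extends to a measure because $\chi$ is multiplicative. For a square, evaluate on a square of models. For a homotopy, choose $L_{Y}$ so large that it also contains the image of $L_{X}$ under the homotopy. The usual isomorphism of cones then matches the two models.

\eqref{item: cone strict}
The kernel of $H^{i} L \to H^{i} \Cone(f)$ is countable and has finite image in $H^{i + 1} L_{X}$. Its elements that map to zero there are the images of those elements of $H^{i} L_{Y}$ that land in the image of $H^{i} f$. They form a compact group, which is therefore finite.

\eqref{item: cone sequence}
The long exact sequence of the models maps to that of the complexes. This map has countable kernel and cokernel on each term, hence also on the image of each arrow. So it is a local isomorphism on each of the short exact sequences. Fubini's formula can be checked on a small compact open subgroup, and it holds for the probability measures on compact groups.
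\end{proof}

If $\Cone(f)$ has countable cohomology, we transport measures between $X$ and $Y$ by requiring that $\mu_{Y}/\mu_{X}$ be the counting measure. If $f$ is an endomorphism, the measure $\mu_{X}/\mu_{X}$ on $\Fib(f)$ does not depend on $\mu_{X}$. We call it the \emph{canonical measure}.

\begin{Prop} \label{prop: determinant}
Let $f$ be an endomorphism of a strict Tate complex $Y$ of $\Q_{p}$-vector spaces with finite-dimensional cohomology. Assume that the natural maps $\beta_{i}$ from the kernel to the cokernel of $H^{i} f$ are bijective. Let $d_{i}$ be the determinant of $H^{i} f$ on its image. Then the canonical measure on $\Fib(f)$ is $\prod_{i} |d_{i}|_{p}^{-(-1)^{i}}$ times the measure obtained from Haar measures on these kernels and cokernels that correspond under the $\beta_{i}$.
\end{Prop}

\begin{proof}
Each $H^{i} Y$ is the direct sum of the kernel and the image of $H^{i} f$. On the image, $f$ multiplies volumes by $|d_{i}|_{p}$. Apply Prop.\ \ref{prop: cones} \eqref{item: cone sequence}.
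\end{proof}

For a complex $X$, let $X^{\PD}$ be the complex of morphisms from its terms to $\Q_{p}/\Z_{p}$.

\begin{Prop} \label{prop: characters}
Let $X$ be a strict Tate complex whose terms are countable unions of compact submodules. Then $H^{-i}(X^{\PD}) = (H^{i} X)^{\PD}$.
\end{Prop}

\begin{proof}
Write $X$ as an increasing union of models $L_{n}$. By Baire's theorem, every compact submodule lies in some $L_{n}$. Hence $X^{\PD} = \varprojlim L_{n}^{\PD}$, with surjective transition maps. The systems $((H^{i} L_{n})^{\PD})_{n}$ satisfy the Mittag-Leffler condition, because $H^{i} L_{n} \to H^{i} X$ has finite kernel. So cohomology commutes with the limit.
\end{proof}

\begin{Prop} \label{prop: closedness}
Let $G$ be a module with a compact open submodule $C$ of countable index. Let $I$ be the union of an increasing sequence of compact submodules $I_{n}$. If $G/(I + pG)$ is countable, then $I$ is closed and $C/(C \cap I)$ is finitely generated over $\Z_{p}$.
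\end{Prop}

\begin{proof}
The image of $C$ in $G/I$ has countable index. By the snake lemma, its reduction modulo $p$ is countable. So $C$ is a countable union of cosets of the groups $pC + (C \cap I_{n})$, and one of these groups is open. For this $n$, the module $C/(C \cap I_{n})$ is finitely generated by the topological Nakayama lemma. All its submodules are closed, so $C \cap I$ is closed.
\end{proof}

\section{Local compactness of de Rham cohomology}
\label{sec: de Rham}

We work in two situations. We refer to \cite{Cre98} for the rings and their topologies.

\begin{Sit} \label{sit: local} \leavevmode
\begin{itemize}
\item
$K_{v} = k_{v}((t))$ with $k_{v}$ finite. The ring $\cR_{\rho}$ is the Fr\'echet ring of Laurent series over $W(k_{v})[1/p]$ that converge for $\rho < |t| < 1$. The Robba ring $\cR$ is the inductive limit of these rings as $\rho \to 1$.
\item
$O \subset \cR$ is the closed subring of series with integral coefficients, and $\Omega = O\,dt$. The ring $O$ is a henselian discrete valuation ring with residue field $K_{v}$.
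\item
$x \in O$ is a unit such that $dx$ generates $\Omega$, and $\sigma$ is a continuous Frobenius lift with $\sigma(x) = x^{p}$. One may take $x = t$.
\item
$T = (D, \nabla, \varphi)$ consists of a finite free $O$-module $D$, a connection $\nabla$ on $D$, and a $\sigma$-linear map $\varphi$ on $V = D[1/p]$ that induces a horizontal isomorphism $\sigma^{\ast} V \cong V$. We put $V_{\cR} = D \otimes_{O} \cR$.
\end{itemize}
\end{Sit}

Every compact submodule of $\cR$ is compact in some $\cR_{\rho}$.

\begin{Sit} \label{sit: global} \leavevmode
\begin{itemize}
\item
$U$ is the complement of a non-empty finite set $S$ of closed points in a smooth projective geometrically connected curve over a finite field $k$. The curve and $S$ are lifted to $W(k)$, and $R$ is the weak completion of the ring of the lift of $U$.
\item
$x \in R$ is a unit such that $dx$ generates the module $\Omega$ of continuous differentials, and $\sigma$ is the Frobenius lift with $\sigma(x) = x^{p}$.
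\item
$T = (D, \nabla, \varphi)$ is as in Situation \ref{sit: local}, with $R$ in place of $O$.
\item
$D$ has a basis $(e_{j})$ such that $\varphi^{-1}(D)$ has a basis $(p^{-h_{j}} e_{j})$ with $h_{j} \in \Z$.
\end{itemize}
\end{Sit}

Any overconvergent $F$-crystal on a curve satisfies these conditions after $S$ is enlarged. For the last one, choose such a basis over the discrete valuation ring $R_{(p)}$. The formation of $\varphi^{-1}(D)$ commutes with localization by Prop.\ \ref{prop: descent} \eqref{item: lattice descent} below, whose proof does not use this condition.

For $v \in S$ we have inclusions $R \subset O_{v} \subset \cR_{v}$, and $\sigma$ extends to these rings. This puts us in Situation \ref{sit: local}. Choose a function $z$ on the lifted curve whose polar divisor is a multiple of the lift of $S$, and which defines a finite flat map to $\mathbb{P}^{1}$. Then $R$ is finite free over $W(k)[z]^{\dagger}$, and
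\begin{equation} \label{eq: projection}
\prod_{v \in S} O_{v} = R \otimes_{W(k)[z]^{\dagger}} O_{\infty}, \qquad
\prod_{v \in S} \cR_{v} = R \otimes_{W(k)[z]^{\dagger}} \cR_{\infty},
\end{equation}
where $O_{\infty}$ and $\cR_{\infty}$ are formed with the parameter $z^{-1}$. We give $R$ and $R[1/p]$ the topology induced from $\prod_{v} \cR_{v}$, in which they are closed.

A \emph{lattice} in $V$ is a finite projective submodule that spans $V$. Put $\theta = \nabla(x\, d/dx)$. Since $1, x, \dots, x^{p - 1}$ is a basis of each of our rings over the image of $\sigma$, we have
\begin{equation} \label{eq: components}
V = \bigoplus_{i = 0}^{p - 1} x^{i} \varphi(V), \qquad
\theta\bigl(x^{i} \varphi(y)\bigr) = x^{i} \varphi\bigl((i + p\theta) y\bigr),
\end{equation}
and likewise for $V_{\cR}$. The next statement is the overconvergent form of a result of Ogus; see \cite[\S 3]{Kat19}.

\begin{Prop} \label{prop: descent} \leavevmode
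\begin{enumerate}
\item \label{item: lattice descent}
If $P$ is a $\theta$-stable lattice, then $P' = \varphi^{-1}(P)$ is a $p\theta$-stable lattice and $P = \bigoplus_{i} x^{i} \varphi(P')$.
\item \label{item: invertible}
For $0 < i < p$, the operator $i + p\theta$ is a topological automorphism of $V_{\cR}$, of $V$, and of every $p\theta$-stable lattice.
\end{enumerate}
\end{Prop}

\begin{proof}
\eqref{item: lattice descent}
Since $\theta$ preserves $D$, the operators $1 - (\theta - i)^{(p - 1) p^{n}}$ converge $p$-adically to the $i$-th projector of \eqref{eq: components}. So the projectors preserve $P$, which gives the decomposition. It says that $\sigma^{\ast} P' \cong P$. Hence $P'$ is a lattice by faithful flatness.

\eqref{item: invertible}
In a basis of $D$, the operator $\theta$ has the form $a\,t\,d/dt + \Theta$, where $a$ and the entries of the matrix $\Theta$ lie in $O$. Its norm on the circle $|t| = s$ is therefore at most $p^{1/2}$ for $s$ close to $1$. So the geometric series for $(i + p\theta)^{-1}$ converges on $V_{\cR}$. Lattices are closed in $V_{\cR}$, or in $\prod_{v} V_{\cR_{v}}$ in the global case, and the rest follows.
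\end{proof}

Put $D' = \varphi^{-1}(D)$. In either situation we define complexes in degrees $0$ and $1$, with differential $\nabla$, by
\[
E = [D \to D \otimes \Omega], \quad
E' = [D' \to p^{-1} D' \otimes \Omega], \quad
N = E \cap E', \quad
\ft = E/N.
\]
Let $\cE$ be the de Rham complex of $V_{\cR}$ in the local situation, and that of $V$ in the global one. We add a subscript $v$ or $U$ when needed. The Hodge filtration $\Fil^{m}$ of $D/p$ is spanned by the $e_{j}$ with $h_{j} \ge m$. This gives the description of $\ft$ in the introduction.

The Frobenius acts on $\cE$, in degree $1$ by $\varphi(y\,dx/x) = p \varphi(y)\,dx/x$. Let $\psi$ be its left inverse that kills the components with $i \ne 0$ in \eqref{eq: components}. By Prop.\ \ref{prop: descent}, these components form a contractible complex. Hence
\begin{equation} \label{eq: Cartier}
\varphi \colon E' \to E \quad \text{and} \quad \psi \colon E \to E'
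\end{equation}
are mutually inverse homotopy equivalences, and so are $\varphi$ and $\psi$ on $\cE$.

Let $P$ be a free module with a finite basis over $O$ or over $W(k)[t^{-1}]^{\dagger}$. For $b \ge 1$, let $C_{b} \subset P$ consist of the vectors whose coordinates $\sum_{j} a_{j} t^{j}$ satisfy $p^{\lfloor j/b \rfloor} \mid a_{-j}$ for all $j \ge 0$. These submodules are compact, and their union is $P$.

\begin{Prop} \label{prop: torsion is countable}
Let $I \subset P$ be the union of an increasing sequence of compact submodules $I_{n}$. In the case of $O$, assume that $I \supset C_{1}$. If $P/I$ is torsion, then it is countable.
\end{Prop}

\begin{proof}
Fix $b$. The closed subgroups $\{y \in C_{2b} \mid p^{n} y \in I_{n}\}$ cover $C_{2b}$, so one of them has finite index. Hence $p^{c} C_{2b} \subset I$ for some $c$. We have $\lfloor j/b \rfloor \ge c + \lfloor j/2b \rfloor$ for all large $j$. Therefore the image of $C_{b}$ in $P/I$ is finitely generated over $\Z_{p}$. Being torsion, it is finite.
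\end{proof}

A \emph{complex of lattices} is a subcomplex $[P \to Q]$ of $[V \to V \otimes \Omega]$ whose terms are lattices.

\begin{Prop} \label{prop: local de Rham}
In Situation \ref{sit: local}, the complex $\cE$ is a strict Tate complex with finite-dimensional cohomology. Every complex of lattices is a strict Tate complex with finitely generated $H^{0}$.
\end{Prop}

\begin{proof}
For $\rho$ close to $1$, let $V_{\rho}$ be the $\cR_{\rho}$-span of a basis of $V$. By the local monodromy theorem \cite{And02, Ked04a, Meb02}, the connection becomes unipotent on a finite \'etale covering of the annulus by another annulus. Hence, for all $\rho$ close to $1$, the de Rham cohomology of $V_{\rho}$ is finite-dimensional and maps isomorphically to that of $V_{\cR}$. Indeed, this is clear for the trivial connection, it passes to extensions, and it descends by the trace.

By the open mapping theorem, $\nabla$ on $V_{\rho}$ has closed image and a continuous linear section over this image. It follows that, for every compact submodule $L^{1} \subset \cE^{1}$,
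\begin{equation} \label{eq: preimage}
\nabla^{-1}(L^{1}) = (\text{a compact module}) \oplus H^{0} \cE.
\end{equation}
If $L^{1}$ spans $H^{1} \cE$, we get a model by replacing $H^{0} \cE$ here by a compact open submodule. Every compact subcomplex lies in such a model, and the cohomology of such a model injects into that of $\cE$. This proves the first assertion.

Let $[P \to Q]$ be a complex of lattices and $\omega \in Q$. We can write $\omega = \nabla y + \eta$ with $y \in V_{\cR}$ and $\eta \in V_{\rho}\,dt$, for a fixed $\rho$ close to $1$. Since $\cR = O[1/p] + \cR_{\rho}$, we may take $y \in V$. Then $\eta$ lies in both $V_{\rho}\,dt$ and $V\,dt$. This intersection is contained in $C_{b}[1/p]$, where $C_{b} \subset Q$ and $b$ does not depend on $\omega$. So $Q/(\nabla P + C_{b})$ is torsion. It is countable by Prop.\ \ref{prop: torsion is countable}.

Let $L^{1} \subset Q$ be any compact submodule containing $C_{b}$, and put $L^{0} = P \cap \nabla^{-1}(L^{1})$. This is a closed submodule of the locally compact module \eqref{eq: preimage}. Suppose that it is not compact. Multiplying an unbounded sequence in $L^{0}$ by suitable powers of $p$ and passing to limits, we find a $\Q_{p}$-line of $H^{0} \cE$ inside $L^{0}$. But a lattice contains no such line. So $[L^{0} \to L^{1}]$ is a model. Its cohomology injects into that of $[P \to Q]$, and its $H^{0}$ is a compact submodule of $H^{0} \cE$. This proves the second assertion.
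\end{proof}

\begin{Prop} \label{prop: global de Rham}
In Situation \ref{sit: global}, let $X_{U}$ be a complex of lattices, with base changes $X_{v}$ to $O_{v}$.
\begin{enumerate}
\item \label{item: global models}
$X_{U}$ and $\cE_{U}$ are strict Tate complexes whose models have finitely generated cohomology.
\item \label{item: cocompact}
$\Cone(X_{U} \to \bigoplus_{v \in S} X_{v})$ is strict and has compact cohomology.
\end{enumerate}
\end{Prop}

\begin{proof}
\eqref{item: global models}
Write $X_{U} = [P \to Q]$. The cohomology of $\cE_{U}$ is finite-dimensional by \cite{Cre98} and the local monodromy theorem. So there is a finitely generated $\Z_{p}$-submodule $Q_{0} \subset Q$ such that $Q/(\nabla P + Q_{0})$ is torsion. This quotient is countable by Prop.\ \ref{prop: torsion is countable}, applied over $W(k)[z]^{\dagger}$.

Let $L^{1} \supset Q_{0}$ be compact. Then $L^{0} = P \cap \nabla^{-1}(L^{1})$ is closed in a product of the compact modules found in the previous proof, so it is compact. By Baire's theorem, $L^{1}$ has finite image in $Q/(\nabla P + Q_{0})$. Thus $[L^{0} \to L^{1}]$ is a model with finitely generated cohomology. For $\cE_{U}$, note that $\cE_{U}/X_{U}$ has countable terms and that every compact subcomplex lies in some $p^{-n} X_{U}$. Strictness holds because a countable submodule of a finitely generated $\Z_{p}$-module is finite.

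\eqref{item: cocompact}
We have $O_{\infty} = W(k)[z]^{\dagger} \oplus z^{-1} W(k)[[z^{-1}]]$. By \eqref{eq: projection}, the quotient $(\bigoplus_{v} X_{v})/X_{U}$ has compact terms. The cone maps to it by a quasi-isomorphism.
\end{proof}

\section{Local duality and Tamagawa measures}
\label{sec: local}

\begin{Def}
Let $\ast$ stand for $K_{v}$ in Situation \ref{sit: local} and for $U$ in Situation \ref{sit: global}. Put
\[
\RG(\ast, T) = \Fib(1 - \varphi \colon N \to E), \qquad
\RG(\ast, V) = \Fib(1 - \varphi \colon \cE \to \cE).
\]
The cone of the inclusion $\RG(\ast, T) \to \RG(\ast, V)$ is denoted by $J_{v}(T)$ in the local case and by $\RG(U, V/T)$ in the global case.
\end{Def}

The $p$-adic completion $\RG(\ast, \widehat{T})$ of $\RG(\ast, T)$ is the usual syntomic complex. A $1$-cocycle of $\RG(\ast, T)$ defines an extension of the unit object by $V$. If the cocycle becomes a coboundary in the completion, then this extension splits over the completed ring. The splitting is overconvergent by Kedlaya's full faithfulness theorem, in its local or its global form \cite{Ked04b}. Therefore
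\begin{equation} \label{eq: injective}
H^{1}(\ast, T) \hookrightarrow H^{1}(\ast, \widehat{T}).
\end{equation}
The cokernel is torsion-free, since the two complexes agree modulo $p$. The target is derived $p$-complete, so it receives no non-zero homomorphism from $\Q_{p}$.

As in the theory of $(\varphi, \Gamma)$-modules \cite{Her98}, duality is proved by passing from $\varphi$ to $\psi$.

\begin{Prop} \label{prop: phi and psi}
The pair of maps $(1, -\psi)$ defines quasi-isomorphisms
\[
\RG(\ast, T) \to \Fib(1 - \psi \colon E \to E + E'), \qquad
\RG(\ast, V) \to \Fib(1 - \psi \colon \cE \to \cE).
\]
They are compatible with each other and with restriction from $U$ to $K_{v}$.
\end{Prop}

\begin{proof}
These are morphisms because $-\psi(1 - \varphi) = 1 - \psi$. The second one is a quasi-isomorphism because $\psi$ is. The cone of the first is the total complex of $N \to E \oplus E \to E + E'$. By \eqref{eq: Cartier}, we may replace the second copy of $E$ by $E'$ along $-\psi$. The two arrows become $y \mapsto (y, (1 - \psi) y)$ and $(a, b) \mapsto (1 - \psi) a - b$. After the change of variable $b \mapsto b + \psi a$, we obtain the exact sequence $0 \to E \cap E' \to E \oplus E' \to E + E' \to 0$.
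\end{proof}

For the rest of this section we are in Situation \ref{sit: local}. The crystal $T^{\vee}$ is the dual module of $D$, with Frobenius determined by $\langle \varphi y, \varphi y' \rangle = p^{-1} \sigma \langle y, y' \rangle$. The residue, followed by the trace to $\Q_{p}$, pairs $\cE^{i}(T)$ with $\cE^{1 - i}(T^{\vee})$. The residue of $\sigma^{\ast} \omega$ is $p$ times the Frobenius conjugate of the residue of $\omega$. The forms $x^{i} \sigma(f)\,dx/x$ with $0 < i < p$ are exact. Hence the transpose of $\varphi$ is $\psi$.

Each $C_{b} \subset O$ is the product of its coefficient groups. Writing out the continuity of a character on these products, we find $O^{\PD} = (\cR/O)\,dt$. Modulo $\Z_{p}$, the annihilators of $E(T^{\vee})$, $E'(T^{\vee})$ and $N(T^{\vee})$ in $\cE$ are $E$, $E'$ and $E + E'$. By Prop.\ \ref{prop: phi and psi}, we get a quasi-isomorphism
\begin{equation} \label{eq: local duality}
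J_{v}(T) \to \Fib\bigl(1 - \psi \colon \cE/E \to \cE/(E + E')\bigr) = \RG(K_{v}, T^{\vee})^{\PD}[-2].
\end{equation}
To pass to cohomology groups, we need strictness. Let $\lambda \colon O \to W(K_{v})$ be the embedding that lifts the identity and satisfies $\lambda \sigma = \Fr \lambda$. A bar will denote base change along $\lambda$ to $W(\overline{K}_{v})$.

\begin{Prop} \label{prop: bounded torsion}
There is an integer $c$ such that $p^{c} A_{v}(T)_{\tor}$ embeds in a finite power of $\Q_{p}/\Z_{p}$. If $\overline{D}$ is ordinary or is the Dieudonn\'e module of a $p$-divisible group, then $A_{v}(T)[p]$ is finite.
\end{Prop}

\begin{proof}
Put $P = \{y \in \overline{D} \mid \varphi y \in \overline{D}\}$. Then $V \cap P = N^{0}$, so $A_{v}(T)_{\tor}$ embeds in the kernel of $1 - \varphi \colon \overline{V}/P \to \overline{V}/\overline{D}$. By the Dieudonn\'e--Manin classification, $(1 - \varphi) P \supset p^{c} \overline{D}$ for some $c$. Hence $p^{c}$ times this kernel lies in the image of the finite-dimensional $\Q_{p}$-vector space $\overline{V}^{\varphi = 1}$. This proves the first assertion.

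Similarly, $A_{v}(T)[p]$ embeds in the kernel of $1 - \varphi \colon P/p \to \overline{D}/p$. In the ordinary case, $\overline{D}$ is a direct sum of crystals of rank one with $\varphi = p^{j} \Fr$, and the kernel is finite. For a $p$-divisible group, $\varphi^{-1}$ is the Verschiebung and $P = \varphi^{-1} \overline{D}$. The kernel is then isomorphic to the group of fixed points of the Verschiebung on $\overline{D}/p$, which is finite.
\end{proof}

\begin{Prop} \label{prop: strict}
The Tate complexes $\RG(K_{v}, T)$ and $J_{v}(T)$ are strict. If $A_{v}(T^{\vee})[p]$ is finite, then $H^{2}(K_{v}, T)$ has a finitely generated open submodule.
\end{Prop}

\begin{proof}
Put $H = H^{2}(K_{v}, T)$. It is the cokernel of the map $d \colon N^{1} \oplus E^{0} \to E^{1}$ given by $d(\omega, y) = (1 - \varphi) \omega - \nabla y$. We first show that $d$ has closed image modulo $p^{n}$.

Consider the continuous ring homomorphism
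\[
\iota \colon W_{n}(K_{v}) \to O/p^{n}, \qquad
(a_{0}, \dots, a_{n - 1}) \mapsto \sum_{i} p^{i}\, \tilde{a}_{i}^{\,p^{n - i}},
\]
where $\tilde{a}_{i}$ is any lift of $a_{i}$. It makes $O/p^{n}$ a finite $W_{n}(K_{v})$-module. Its image is killed by $d/dt$, and we have $\sigma \iota = \iota \Fr$ and $\lambda \iota = \Fr^{n}$. By the open mapping theorem, the last identity shows that the injection $\lambda \colon O/p^{n} \to W_{n}(K_{v})$ is continuous.

Choose generators $g_{1}, \dots, g_{m}$ of $(N^{1} \oplus E^{0})/p^{n}$ over $W_{n}(K_{v})$. Then
\[
d\Bigl(\sum_{j} \iota(\alpha_{j}) g_{j}\Bigr) = \sum_{j} \bigl(\iota(\alpha_{j}) u_{j} + \iota(\Fr \alpha_{j}) u'_{j}\bigr)
\]
for fixed $u_{j}, u'_{j} \in E^{1}/p^{n}$. So $\lambda$ carries the image of $d$ onto the image on $K_{v}$-points of a homomorphism of algebraic groups $W_{n}^{m} \to W_{n}^{\operatorname{rank} D}$. For a torsor under an algebraic group over a local field, the image of the map on rational points is locally closed \cite[Thm.\ 1.2]{GGMB14}. A locally closed subgroup is closed. This proves the claim.

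Thus $H/p^{n} H$ is locally compact. By \eqref{eq: local duality} in degree $0$, its dual is $A_{v}(T^{\vee})[p^{n}]$. Hence the dual of $p^{c} H/p^{c + 1} H$ is isomorphic to $p^{c} (A_{v}(T^{\vee})[p^{c + 1}])$. This group is finite for some $c$ by Prop.\ \ref{prop: bounded torsion}.

Let $I$ be the image of $1 - \varphi \colon H^{1} N \to H^{1} E$, so that $H = H^{1} E/I$. The submodule $G = I + p^{c} H^{1} E$ is closed, and $G/(I + pG) = p^{c} H/p^{c + 1} H$ is finite. By Prop.\ \ref{prop: closedness}, $I$ is closed. If $A_{v}(T^{\vee})[p]$ is finite, we can take $c = 0$, and the same proposition gives the last assertion.

The image of $H^{0} N \to H^{0} E$ is closed as well. So $\RG(K_{v}, T)$ is strict by Prop.\ \ref{prop: cones} \eqref{item: cone strict} and Prop.\ \ref{prop: local de Rham}. Every $\Z_{p}$-submodule of a finite-dimensional $\Q_{p}$-vector space is closed. So $\RG(K_{v}, V)$ and $J_{v}(T)$ are strict too.
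\end{proof}

Now Prop.\ \ref{prop: characters} and \eqref{eq: local duality} give bijections $H^{i} J_{v}(T) \to H^{2 - i}(K_{v}, T^{\vee})^{\PD}$. They are continuous, because the residue pairing is continuous on products of compact sets. They are homeomorphisms by the open mapping theorem. This proves Thm.\ \ref{main: local} \eqref{item: local duality}. In particular, $H^{2} J_{v}(T)$ is discrete, and we always give it the counting measure.

Put $F_{N} = \Cone(N \to \cE)$ and $F_{E} = \Cone(E \to \cE)$. These are strict Tate complexes. We have
\[
J_{v}(T) = \Fib(1 - \varphi \colon F_{N} \to F_{E}),
\]
and there is a natural quasi-isomorphism $\Fib(1 \colon F_{N} \to F_{E}) \to \ft_{v}$.

\begin{Def} \label{def: Tamagawa}
Given a measure on $\ft_{v}$, choose measures on $F_{N}$ and $F_{E}$ whose quotient induces it. The same quotient defines a measure on $J_{v}(T)$, which does not depend on the choice. We call it the \emph{Tamagawa measure}.
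\end{Def}

This gives the measures of Thm.\ \ref{main: local} \eqref{item: measure}. The complex $N$ may depend on the Frobenius lift. The next proposition shows that the resulting theory does not. Its proof uses the d\'ecalage of \cite[\S 8]{BO78}; compare \cite[\S 3]{Kat19}.

\begin{Prop} \label{prop: independence}
Up to homotopy equivalence, the diagram $1, \varphi \colon F_{N} \rightrightarrows F_{E}$ does not depend on $(x, \sigma)$. Hence the same holds for $J_{v}(T)$, for $\ft_{v}$ up to quasi-isomorphism, and for the correspondence between their measures.
\end{Prop}

\begin{proof}
Let $\sigma_{1}$ and $\sigma_{2}$ be two lifts. Put $\delta = \sigma_{2}(t) - \sigma_{1}(t) \in pO$ and $\partial = \nabla(d/dt)$. The two Frobenius maps are related by Taylor's formula, which converges on $V_{\cR}$. It says that
\begin{equation} \label{eq: Taylor}
\varphi_{2} - \varphi_{1} = \nabla \kappa + \kappa \nabla, \qquad
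\kappa(y\,dt) = \sum_{n \ge 1} \frac{\delta^{n}}{n!} \varphi_{1}(\partial^{n - 1} y).
\end{equation}
Note that $\delta^{n}/n! \in pO$ for $n \ge 1$, also when $p = 2$. So the $\nabla$-stable lattice $D''$ generated by $\varphi_{j}(D)$ does not depend on $j$, and $\kappa(E^{1}) \subset p D''$.

For $\nabla$-stable lattices $P \supset Q$, let $\eta(P, Q)$ be the complex
\[
\bigl[\{y \in P \mid \nabla y \in Q \otimes \Omega\} \to Q \otimes \Omega\bigr].
\]
Put $\widetilde{E} = \eta(D'', p D'')$ and $\widetilde{N} = \eta(D'' \cap D, p D'' \cap D) = \widetilde{E} \cap E$. These do not depend on $j$. Decompose them by Prop.\ \ref{prop: descent}. The components with $i = 0$ are $\varphi_{j}(E)$ and $\varphi_{j}(N_{j})$, and the other components are contractible. So $\varphi_{j}$ induces a homotopy equivalence from $F_{N_{j}}$ to $\Cone(\widetilde{N} \to \cE)$. It turns the pair of maps $(1, \varphi_{j})$ into the pair $(\psi_{j}, 1)$.

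By \eqref{eq: Taylor}, the two homotopy equivalences $\varphi_{j} \colon E \to \widetilde{E}$ are homotopic. Hence so are their inverses $\psi_{j}$. All these homotopies extend to $\cE$. Restricting to $\widetilde{N}$ and using Prop.\ \ref{prop: cones} \eqref{item: cone measure}, we get the result.
\end{proof}

The same argument applies to $\RG(K_{v}, T)$ and to the global complexes. The next proposition and Prop.\ \ref{prop: bounded torsion} prove Thm.\ \ref{main: local} \eqref{item: compact}.

\begin{Prop} \label{prop: compact}
If $A_{v}(T)[p]$ is finite, then $H^{1}(K_{v}, T)$ is compact and $B_{v}(T^{\vee})$ is discrete. If also $H^{0}(K_{v}, V) = 0$, then $A_{v}(T)$ is compact.
\end{Prop}

\begin{proof}
We have an exact sequence $H^{1}(K_{v}, V^{\vee}) \to B_{v}(T^{\vee}) \to H^{2}(K_{v}, T^{\vee})$. By Prop.\ \ref{prop: strict}, the middle term has a finitely generated open submodule. If it were not discrete, it would admit a non-zero continuous homomorphism to $\Q_{p}$. The dual would be a non-zero homomorphism $\Q_{p} \to H^{1}(K_{v}, T)$, which contradicts \eqref{eq: injective}. So $B_{v}(T^{\vee})$ is discrete and its dual is compact. If $H^{0}(K_{v}, V) = 0$, then $A_{v}(T)$ is a closed subgroup of $H^{1}(K_{v}, T)$.
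\end{proof}

\section{Global duality and the Tamagawa number formula}
\label{sec: global}

We work in Situation \ref{sit: global}. Sums over $v$ run through $S$. Put
\[
\RG_{c}(U, T) = \Fib\Bigl(\RG(U, T) \to \bigoplus_{v} \RG(K_{v}, T)\Bigr),
\]
and define $\RG_{c}(U, V)$ in the same way. The total complex of the resulting square is
\begin{equation} \label{eq: two cones}
Z = \Cone\Bigl(\RG(U, V/T) \to \bigoplus_{v} J_{v}(T)\Bigr)
= \Cone\bigl(\RG_{c}(U, T) \to \RG_{c}(U, V)\bigr)[1].
\end{equation}

The complex $\Fib(\cE_{U} \to \bigoplus_{v} \cE_{v})$ computes the rigid cohomology $\mathcal{H}^{i}_{c}$ of $V$ with compact support \cite{Cre98}, and $\RG_{c}(U, V)$ is the fiber of $1 - \varphi$ on it. Only $\mathcal{H}^{1}_{c}$ and $\mathcal{H}^{2}_{c}$ can be non-zero. With determinants taken over $\Q_{p}$, the trace formula \cite{ELS93} reads
\begin{equation} \label{eq: trace}
L_{S}(T, s) = \frac{\det(1 - p^{-s} \varphi \mid \mathcal{H}^{1}_{c})}{\det(1 - p^{-s} \varphi \mid \mathcal{H}^{2}_{c})}.
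\end{equation}

\begin{Prop} \label{prop: global duality}
All the complexes above are strict Tate complexes, and $\RG_{c}(U, T)$ has compact cohomology. There are compatible isomorphisms
\begin{gather*}
H^{i}_{c}(U, T) \cong H^{3 - i}(U, V^{\vee}/T^{\vee})^{\PD}, \qquad
H^{i}_{c}(U, V) \cong H^{3 - i}(U, V^{\vee})^{\PD}, \\
H^{i} Z \cong H^{2 - i}(U, T^{\vee})^{\PD}.
\end{gather*}
\end{Prop}

\begin{proof}
The complexes $\RG(U, T)$ and $\RG(U, V)$ have models with finitely generated cohomology, so they are strict. The complex $\RG(U, V/T)$ has countable cohomology. By Prop.\ \ref{prop: global de Rham} \eqref{item: cocompact}, $\RG_{c}(U, T)$ is the fiber of a morphism between strict complexes with compact cohomology. So it is strict with compact cohomology. The strictness of $\RG_{c}(U, V)$ and $Z$ follows from Prop.\ \ref{prop: cones} \eqref{item: cone strict}.

Put $\Omega_{S} = \bigoplus_{v} \cR_{v} \otimes_{R} \Omega$ and $\Omega_{S}^{0} = \bigoplus_{v} O_{v} \otimes_{R} \Omega$. The sum of the residue pairings identifies the character groups of $R[1/p]/R$, $R[1/p]$ and $R$ with
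\[
\Omega_{S}^{0}/\Omega, \qquad \Omega_{S}/\Omega[1/p], \qquad \Omega_{S}/(\Omega[1/p] + \Omega_{S}^{0}),
\]
respectively. For the affine line this is seen on coefficients. The general case follows from \eqref{eq: projection}, duality for the finite flat map $z$, and the compatibility of residues with traces. By the last condition of Situation \ref{sit: global}, the complex $E + E'$ has free terms and is the dual complex of lattices to $N(T^{\vee})$. We now apply Prop.\ \ref{prop: phi and psi} and Prop.\ \ref{prop: characters} exactly as in the local case.
\end{proof}

The first description of $Z$ in \eqref{eq: two cones} gives the exact sequence of Thm.\ \ref{main: global} \eqref{item: PT}. Its first map is injective because $V/N^{0}_{U}$ injects into $\bigoplus_{v} V_{\cR_{v}}/N^{0}_{v}$. The sequence shows that
\begin{equation} \label{eq: dual Selmer}
\Sel(T)^{\PD} = \Sigma(T^{\vee}), \quad \text{where} \quad
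\Sigma(T) = \Ker\Bigl(H^{2}(U, T) \to \bigoplus_{v} H^{2}(K_{v}, T)\Bigr).
\end{equation}
The group $\Sigma(T)$ is the image of the compact group $H^{2}_{c}(U, T)$. It is finitely generated, because $H^{2}(U, T)$ has a finitely generated open submodule. The same holds for $T^{\vee}$. This completes the proof of Thm.\ \ref{main: global} \eqref{item: PT}.

We now fix measures. Normalize the measures on the $\ft_{v}$ as in the introduction. Choose measures on $\cE_{U}$, $\cE_{v}$ and $E_{v}$ arbitrarily. Transport the first of these to $E_{U}$ and $N_{U}$. Choose the measure on $N_{v}$ so that $\Cone(N_{v} \to E_{v})$ induces the given measure on $\ft_{v}$. All our complexes are iterated cones of these, so they acquire measures by Prop.\ \ref{prop: cones}. The two descriptions in \eqref{eq: two cones} give the same measure on $Z$.

\begin{Prop} \label{prop: four measures}
The measure on $J_{v}(T)$ is the Tamagawa measure. The measure on $\RG(U, V/T)$ is the counting measure, and that on $\RG_{c}(U, V)$ is the canonical measure. We have $\vol \RG_{c}(U, T) = 1$.
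\end{Prop}

\begin{proof}
The first three assertions follow from the choices. For the last one, let $Q_{N}$ and $Q_{E}$ be the cones of Prop.\ \ref{prop: global de Rham} \eqref{item: cocompact} for $N$ and $E$. By Prop.\ \ref{prop: cones} \eqref{item: cone sequence}, the cone of \emph{any} morphism $Q_{N} \to Q_{E}$ has volume $\vol(Q_{E})/\vol(Q_{N})$. The cone of $1 - \varphi$ is $\RG_{c}(U, T)[2]$. The cone of the inclusion is quasi-isomorphic to $\Cone(\ft_{U} \to \bigoplus_{v} \ft_{v})$, with the counting measure on $\ft_{U}$. Its volume is $1$ by the normalization.
\end{proof}

The following case needs no purity.

\begin{Prop} \label{prop: non-vanishing case}
Assume that $1 - \varphi$ is bijective on $\mathcal{H}^{1}_{c}$ and $\mathcal{H}^{2}_{c}$. Then $\Sel(T)$ is finite, and the conclusions of Thm.\ \ref{main: global} \eqref{item: formula} hold with $r = 0$.
\end{Prop}

\begin{proof}
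The complex $\RG_{c}(U, V)$ is acyclic. So $H^{i} Z = H^{i + 2}_{c}(U, T)$ is compact. It vanishes for $i \ge 2$ for reasons of degree, and for $i < 0$ by Thm.\ \ref{main: global} \eqref{item: PT}. By Prop.\ \ref{prop: determinant} and \eqref{eq: trace}, the volume of $\RG_{c}(U, V)[1]$ is $|L_{S}(T, 0)|_{p}^{-1}$. The second description of $Z$ and Prop.\ \ref{prop: four measures} give
\[
\vol(H^{0} Z)/\vol(H^{1} Z) = |L_{S}(T, 0)|_{p}^{-1}.
\]

By the first description, a model of $\bigoplus_{v} J_{v}(T)$ is a model of $Z$ with the same measure. So $A \to H^{0} Z$ and $B \to H^{1} Z$ are local isomorphisms, and we may use the measures transported along them. We have $H^{1} Z = H^{0}(U, V^{\vee}/T^{\vee})^{\PD}$ and an exact sequence
\[
0 \to A/H^{0}(U, V/T) \to H^{0} Z \to \Sel(T) \to 0.
\]
The subgroup on the left is open in a compact group. So it is compact, $\Sel(T)$ is finite, and the formula follows.
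\end{proof}

Let $T$ be pure of weight $w$. Then $\mathcal{H}^{1}_{c}$ has weights $\le w + 1$ and $\mathcal{H}^{2}_{c}$ is pure of weight $w + 2$ \cite{Ked06}. So Prop.\ \ref{prop: non-vanishing case} proves Thm.\ \ref{main: global} \eqref{item: formula} for $w \le -2$. Also, $H^{0} \cE_{v}$ has weights $\le w$ \cite[\S 10]{Cre98}, so $H^{0}(K_{v}, V) = 0$ for $w < 0$.

Now let $w = -1$. Then $T^{\vee}$ also has weight $-1$, and $H^{1} \cE_{v}$ is dual to $H^{0} \cE_{v}(T^{\vee})$. Hence $\RG(K_{v}, V)$ is acyclic. It follows that
\[
A_{v}(T) = H^{1}(K_{v}, T), \qquad B_{v}(T) = H^{2}(K_{v}, T), \qquad H^{i}_{c}(U, V) = H^{i}(U, V).
\]
The groups $H^{1}(U, V)$ and $H^{2}(U, V)$ are the kernel and the cokernel of $1 - \varphi$ on $\mathcal{H}^{1}_{c}$, and $H^{0}(U, V) = 0$.

\begin{Def}
Let $\beta \colon H^{1}(U, V) \to H^{2}_{c}(U, V)$ be the natural map from this kernel to this cokernel. The \emph{height pairing} $h \colon H^{1}(U, V) \times H^{1}(U, V^{\vee}) \to \Q_{p}$ is the composite of $\beta$ with the residue pairing of Prop.\ \ref{prop: global duality}.
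\end{Def}

\begin{Prop} \label{prop: central case}
For $w = -1$, the assertions of Thm.\ \ref{main: global} \eqref{item: height} and \eqref{item: formula} hold.
\end{Prop}

\begin{proof}
We first show that $\Lambda^{1} = H^{1}(U, T)/\tor$ is finitely generated. The torsion of $H^{1}(U, \widehat{T})$ is a quotient of $H^{0}(U, V/T)$ with no non-zero divisible subgroup. It has bounded exponent by Prop.\ \ref{prop: bounded torsion}. So $H^{1}(U, \widehat{T})/\tor$ is derived $p$-complete. By \eqref{eq: injective}, $\Lambda^{1}$ contains no $\Q_{p}$-line. Since it spans the finite-dimensional space $H^{1}(U, V)$, it is a $\Z_{p}$-lattice there. The same holds for $T^{\vee}$.

Let $\Lambda^{2}$ be the image of $H^{2}_{c}(U, T)$ in $H^{2}_{c}(U, V)$. It is the kernel of $H^{2}_{c}(U, V) \to H^{1} Z$. By Prop.\ \ref{prop: global duality},
\[
\Lambda^{2} = \Hom\bigl(H^{1}(U, T^{\vee}), \Z_{p}\bigr).
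\]
The map $H^{2}(U, T) \to H^{2}(U, V)$ is a local isomorphism, and it sends the compact group $\Sigma = \Sigma(T)$ onto the lattice $\Lambda^{2}$. So $\Sigma$ is open. Its torsion subgroup is finite and is the quotient of $\Sel(T)$ by $H^{1}(U, V)/\Lambda^{1}$. Hence $\Sigma_{\tor} = \Sha(T)$ and $r = \dim H^{1}(U, V)$. Applying this to $T^{\vee}$ and using \eqref{eq: dual Selmer}, we get $\Sha(T)^{\PD} = \Sha(T^{\vee})$.

By \eqref{eq: trace}, the order of $L_{S}(T, s)$ at $0$ is the dimension of the generalized kernel of $1 - \varphi$ on $\mathcal{H}^{1}_{c}$. It is at least $r$, with equality if and only if $\beta$ is bijective. This proves \eqref{item: height}.

Assume that $\beta$ is bijective, and let $L^{\ast}$ be the limit in \eqref{item: formula}. Consider the exact sequence
\begin{multline} \label{eq: central sequence}
0 \to H^{1}_{c}(U, T) \to H^{1}(U, T) \to A \to H^{2}_{c}(U, T) \\
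\to H^{2}(U, T) \to B \to H^{3}_{c}(U, T) \to 0.
\end{multline}
The quasi-isomorphisms $\bigoplus_{v} J_{v}(T) \to \bigoplus_{v} \RG(K_{v}, T)[1]$ and $\RG_{c}(U, V)[1] \to \RG(U, V)[1]$ change the measures by the same factor, namely the volume of the acyclic complex $\bigoplus_{v} \RG(K_{v}, V)$. This factor cancels in $\RG_{c}(U, T)$. Let $m$ be a Haar measure on $H^{1}(U, V)$. By Prop.\ \ref{prop: cones}, \ref{prop: determinant} and \ref{prop: four measures}, the following measures on \eqref{eq: central sequence} are compatible:
\begin{itemize}
\item the probability measures on the groups $H^{i}_{c}(U, T)$;
\item the Tamagawa measures on $A$ and $B$;
\item the pullbacks of $|L^{\ast}|_{p}^{-1} m$ to $H^{1}(U, T)$ and of $\beta_{\ast} m$ to $H^{2}(U, T)$.
\end{itemize}

The torsion subgroup $H^{0}(U, V/T)$ of $H^{1}(U, T)$ is discrete, and it injects into $A$. The map $H^{1}(U, T) \to A$ has compact kernel, closed image and compact cokernel. So this subgroup is discrete and cocompact in $A$. Divide both $H^{1}(U, T)$ and $A$ by it. Next, the kernel $H^{2}(U, T)/\Sigma$ of $B \to H^{3}_{c}(U, T)$ is discrete. So this map is a local isomorphism onto $H^{0}(U, V^{\vee}/T^{\vee})^{\PD}$. Compatibility now says that
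\[
|L^{\ast}|_{p}^{-1}\, m(\Lambda^{1}) \cdot \vol\bigl(H^{0}(U, V^{\vee}/T^{\vee})^{\PD}\bigr)
= \vol\bigl(A/H^{0}(U, V/T)\bigr) \cdot \vol(\Sigma).
\]
Finally, $\vol(\Sigma) = \# \Sha(T) \cdot m(\beta^{-1} \Lambda^{2})$ and $m(\beta^{-1} \Lambda^{2})/m(\Lambda^{1}) = |\disc h|_{p}^{-1}$.
\end{proof}

This finishes the proof of Thm.\ \ref{main: global}. It remains to add the other primes, for which the argument is standard.

\begin{proof}[Proof of Thm.\ \ref{main: motives}]
The Frobenius polynomials of $V_{l}$ at the points of $U$ have rational coefficients and do not depend on $l$, including $l = p$ \cite{Del80, KM74}. So each $V_{l}$ is pure of weight $w$ and has the $L$-function $L_{S}(M, s)$, which lies in $\Q(p^{-s})$. By weights and the hypothesis, Frobenius does not have the eigenvalue $1$ on the geometric cohomology of any $V_{l}$ with compact support. In particular, $L_{S}(M, 0) \in \Q^{\times}$. Its $p$-part is given by Prop.\ \ref{prop: non-vanishing case}.

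Let $l \ne p$. The groups $H^{j}_{c}(U, T_{l})$ are finite and equal to $H^{j - 1}_{c}(U, V_{l}/T_{l})$. They vanish unless $j = 2, 3$. The trace formula gives
\[
|L_{S}(M, 0)|_{l}^{-1} = \# H^{2}_{c}(U, T_{l})/\# H^{3}_{c}(U, T_{l}).
\]
By Artin--Verdier duality \cite[II, \S 3]{Mil06}, $H^{3}_{c}(U, T_{l})$ is dual to $H^{0}(U, V_{l}^{\vee}/T_{l}^{\vee})$. The localization sequence for $V_{l}/T_{l}$ then gives
\[
|L_{S}(M, 0)|_{l}^{-1}
=
\frac{\# \Sha(T_{l}) \cdot \prod_{v \in S} \# H^{0}(K_{v}, V_{l}/T_{l})}
{\# H^{0}(U, V_{l}/T_{l}) \cdot \# H^{0}(U, V_{l}^{\vee}/T_{l}^{\vee})}.
\]
Fix a closed point of $U$. The weights $w$ and $-2 - w$ are non-zero. So the Frobenius polynomials of $M$ and $M^{\vee}$ at this point take non-zero rational values at $1$. Hence the denominator is $1$ for almost all $l$. So is the left-hand side, and therefore so is each factor of the numerator. Taking the product over all primes proves the theorem.
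\end{proof}

\section{Good reduction and abelian varieties}
\label{sec: comparison}

We return to Situation \ref{sit: local}. Let $\cR^{+} \subset \cR$ be the ring of functions on the open unit disc.

Suppose first that $\sigma$ preserves $W(k_{v})[[t]]$ and that $T$ comes from an $F$-crystal $D^{+}$ over this ring. Let $E^{+}$ and $\cE^{+}$ be the de Rham complexes of $D^{+}$ and $D^{+} \otimes \cR^{+}$. Put $N^{+} = N \cap E^{+}$ and $\ft^{+} = E^{+}/N^{+}$. Let $J^{+} \subset J_{v}(T)$ be the subcomplex formed from $N^{+}$, $E^{+}$ and $\cE^{+}$. It is the complex of integral points. Let $P_{v}$ be the Euler polynomial of the special fiber.

\begin{Prop} \label{prop: good reduction}
Assume that $P_{v}(1) \ne 0$. Then $J^{+}$ has compact cohomology and $J_{v}(T)/J^{+}$ has countable cohomology. If $\ft^{+}$ has measure $1$, then $\vol(J^{+}) = |P_{v}(1)|_{p}^{-1}$.
\end{Prop}

\begin{proof}
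By Dwork's trick, the connection on $D^{+} \otimes \cR^{+}$ is trivial. So $\cE^{+}$ is a strict Tate complex whose cohomology is the special fiber of $V$, placed in degree $0$. The subgroup $\cR^{+}/W(k_{v})[[t]]$ of $\cR/O$ has countable index. So $J_{v}(T)/J^{+}$ has countable cohomology, and the measure on $J^{+}$ is given by Def.\ \ref{def: Tamagawa} applied to $N^{+}$, $E^{+}$ and $\cE^{+}$.

Give the compact complexes $N^{+}$ and $E^{+}$ volume $1$. Then both $\ft^{+}$ and $\Fib(1 - \varphi \colon N^{+} \to E^{+})$ have volume $1$. The fiber of $1 - \varphi$ on $\cE^{+}$ is acyclic, and it has volume $|P_{v}(1)|_{p}^{-1}$ by Prop.\ \ref{prop: determinant}.
\end{proof}

Now let $G$ be an abelian variety over $K$ with arbitrary reduction at $v$. Let $T$ be its covariant Dieudonn\'e crystal, normalized so that $\Q_{p}/\Z_{p}$ corresponds to the unit object. It is overconvergent \cite[\S 4]{KT03} and pure of weight $-1$. We have $N^{1} = E^{1}$, and $N^{0}$ is the inverse image of the Hodge filtration. So $\ft_{v} = \Lie G_{K_{v}}$. By what we have proved, $A_{v}(T) = H^{1}(K_{v}, T)$ is compact and $B_{v}(T)$ is discrete.

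A $1$-cocycle $(y, \omega)$ of the completed syntomic complex defines an extension of Dieudonn\'e crystals with an extra basis vector $e$, by $(1 - \varphi) e = y$ and $\nabla e = \omega$. The Dieudonn\'e functor is an equivalence over a local field and over its valuation ring \cite{dJ95}. Hence
\[
H^{1}(K_{v}, \widehat{T}) = \Ext^{1}\bigl(\Q_{p}/\Z_{p}, G[p^{\infty}]\bigr).
\]
The Kummer map embeds the $p$-adic completion $G(K_{v})^{\wedge}$ in this group, with torsion-free cokernel.

Choose a finite Galois extension $L = k_{L}((u))$ of $K_{v}$ over which $G$ is semistable, and let $\fm$ be the maximal ideal of $k_{L}[[u]]$. Put $\Lambda = W(k_{L})[[u]]$, with $\sigma(u) = u^{p}$. Let $\mathcal{G}$ be the formal group of the semi-abelian model. It is $p$-divisible. The log Dieudonn\'e crystal of \cite[\S 4]{KT03} gives a functorial $\Lambda$-lattice $D^{+}$ in the base change $D_{L}$ of $D$. It is stable under $p\varphi$ and has a logarithmic connection with nilpotent residue. It contains the Dieudonn\'e module $D_{\mathcal{G}}$ of $\mathcal{G}$, and the quotient is a unit-root crystal. For $n \ge 1$, put
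\[
E_{n} = [u^{n} D^{+} \to u^{n} D^{+} du/u], \qquad
X_{n} = \Fib(1 - \varphi \colon N \cap E_{n} \to E_{n}).
\]

\begin{Prop} \label{prop: points}
The Kummer map identifies $\mathcal{G}(\fm^{n})$ with $H^{1} X_{n}$, and $G(K_{v})^{\wedge}$ with $A_{v}(T)$.
\end{Prop}

\begin{proof}
For a unit-root crystal, $1 - \varphi$ is bijective on multiples of $u^{n}$. So we may replace $D^{+}$ by $D_{\mathcal{G}}$ in computing $H^{1} X_{n}$. As $\mathcal{G}$ is connected, the syntomic complex of its special fiber is acyclic. Hence $H^{1} X_{1}$ is the group of extensions of $\Q_{p}/\Z_{p}$ by $\mathcal{G}[p^{\infty}]$ over $k_{L}[[u]]$. This is $\mathcal{G}(\fm)$ by Kummer theory.

The map $\varphi$ vanishes on the graded pieces of the filtration by powers of $u$. So $X_{n}/X_{n + 1}$ has cohomology only in degree $1$, equal to $u^{n} \Lie \mathcal{G}/u^{n + 1} \Lie \mathcal{G}$. Therefore $H^{1} X_{n}$ is a subgroup of $\mathcal{G}(\fm)$ with the same index as $\mathcal{G}(\fm^{n})$.

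Let $(y, \omega)$ be a cocycle of $X_{n}$. We have $\varphi^{j} y \in p^{-j} u^{n p^{j}} D_{\mathcal{G}}$. So $\sum_{j \ge 0} \varphi^{j} y$ converges over the completed divided power envelope of $u^{n}$ in $\Lambda$. There, $e - \sum_{j} \varphi^{j} y$ is horizontal and fixed by $\varphi$. The Dieudonn\'e functor is fully faithful over the complete intersection $k_{L}[u]/u^{n}$ \cite{dJM99}. So the extension of $p$-divisible groups splits modulo $u^{n}$. This shows that $H^{1} X_{n} \subset \mathcal{G}(\fm^{n})$, and equality follows.

The logarithmic de Rham complex of $u^{n} D^{+} \otimes \cR^{+}$ is acyclic by Dwork's trick. As in Prop.\ \ref{prop: good reduction}, it follows that $H^{1} X_{n}$ has countable index in the compact group $H^{1}(L, T)$, hence finite index. It also has finite index in $G(L)^{\wedge}$. Both $H^{1}(L, T)$ and $G(L)^{\wedge}$ are subgroups of $H^{1}(L, \widehat{T})$ with torsion-free quotient, so they are equal. By corestriction and the same torsion-freeness, a class over $K_{v}$ lies in either subgroup if and only if its restriction to $L$ does. This gives the equality over $K_{v}$.
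\end{proof}

The last proposition completes the proof of Thm.\ \ref{main: local} \eqref{item: abelian}.

\begin{Prop}
Let $\nu$ be a Haar measure on $\Lie G_{K_{v}}$, and give $B_{v}(T)$ the counting measure. Then the Tamagawa measure $\mu$ on $A_{v}(T)$ agrees near the origin with the Haar measure on the analytic group $G(K_{v})$ attached to $\nu$.
\end{Prop}

\begin{proof}
Put $H_{N} = H^{0} F_{N}$ and $H_{E} = H^{0} F_{E}$. These are the quotients of the group $\{y \in V_{\cR} \mid \nabla y \in E^{1}\}$ by $N^{0}$ and by $D$. Let $\pi \colon H_{N} \to H_{E}$ be the projection. Its kernel is $\Lie G_{K_{v}}$, and the kernel of $\pi - \varphi$ is $A_{v}(T)$. The groups $H^{1} F_{N}$ and $H^{1} F_{E}$ are discrete, being dual to the $H^{0}$ of complexes of lattices. So Def.\ \ref{def: Tamagawa} and Prop.\ \ref{prop: cones} \eqref{item: cone sequence} show that
\begin{equation} \label{eq: same volume}
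\mu\bigl(C \cap A_{v}(T)\bigr) = \nu\bigl(C \cap \Lie G_{K_{v}}\bigr)
\end{equation}
for every compact open subgroup $C \subset H_{N}$ with $(\pi - \varphi) C = \pi C$. We construct such subgroups from $L$.

Define $H_{N, L}$ and $H_{E, L}$ in the same way over $L$. Their invariants under $\Gal(L/K_{v})$ are $H_{N}$ and $H_{E}$, because the integral Robba ring of $L$ is finite \'etale and Galois over $O$. Let $C^{n}_{N}$ and $C^{n}_{E}$ be the images in them of the elements $y \in u^{n} D^{+} \otimes \cR^{+}$ with $\nabla y$ integral. The map $\nabla$ identifies these subgroups with $H^{1}(N \cap E_{n})$ and $H^{1} E_{n}$. They are compact and of countable index, hence open, and they shrink to $0$ as $n$ grows. We have $\varphi C^{n}_{N} \subset C^{pn}_{E}$ and an exact sequence
\begin{equation} \label{eq: congruence}
0 \to u^{n} \Lie \mathcal{G} \to C^{n}_{N} \xrightarrow{\pi} C^{n}_{E} \to 0.
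\end{equation}
The kernel of $\pi - \varphi$ on $C^{n}_{N}$ is $H^{1} X_{n} = \mathcal{G}(\fm^{n})$.

By \eqref{eq: Taylor} and the inclusion $p \varphi(D_{L}) \subset D_{L}$, the map $\varphi \colon H_{N, L} \to H_{E, L}$ does not depend on the Frobenius lift. An element $g$ of the Galois group has another lift $g'$ that preserves $\Lambda$ and $u \Lambda$. By functoriality, $g'$ preserves $D^{+}$. Taylor's formula gives $g y - g' y \in p D_{L} \subset N^{0}$ whenever $\nabla y$ is integral. Hence $C^{n}_{N}$ and $C^{n}_{E}$ are Galois stable.

Let $C^{n} = C^{n}_{N} \cap H_{N}$. Choose $c \ge 0$ such that $\fm^{-c}$ contains an element of trace $1$. Averaging with this element shows that a Galois $1$-cocycle with values in $u^{n} \Lie \mathcal{G}$ is a coboundary in $u^{n - c} \Lie \mathcal{G}$. By \eqref{eq: congruence}, we get $C^{n}_{E} \cap H_{E} \subset \pi C^{n - c}$ for $n > c$. For such $n$,
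\[
\varphi C^{n} \subset \pi C^{pn - c} \subset \pi C^{n + 1}.
\]
Successive approximation now gives $(\pi - \varphi) C^{n} = \pi C^{n}$. By \eqref{eq: same volume},
\[
\mu\bigl(G(K_{v}) \cap \mathcal{G}(\fm^{n})\bigr) = \nu\bigl(\Lie G_{K_{v}} \cap u^{n} \Lie \mathcal{G}\bigr).
\]
An analytic chart of $G$ over $K_{v}$ that is tangent to the identity maps $u^{n} \Lie \mathcal{G}$ onto $\mathcal{G}(\fm^{n})$ for large $n$. So the classical measure satisfies the same equality.
\end{proof}

\end{document}
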